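\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pow}{\mathcal{P}}

\begin{document}

\title[The Universal Baire Property for projective sets]{On the Strength of the Universal Baire Property for Projective Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Woodin showed that all projective sets become Universally Baire when infinitely many strong cardinals are collapsed. We prove that his hypothesis is optimal: if all projective sets are Universally Baire, then there is an inner model with infinitely many strong cardinals. No uniformization or generic absoluteness is assumed. We also show that if all sets of reals in $L(\R)$ are Universally Baire, then there is an inner model with a Woodin cardinal and $\Pi^1_2$ sets are determined.
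\end{abstract}

\maketitle

\section{Introduction}

\noindent Here are two ways of saying that forcing cannot disturb the projective sets.
\begin{enumerate}
\item Every projective set is Universally Baire.
\item Projective statements with real parameters are absolute between any set generic extension and its further set generic extensions.
\end{enumerate}

\noindent At the bottom of the hierarchy they agree. By Theorem 3.4 of Feng, Magidor and Woodin \cite{FMW}, (1) for $\Sigma^1_2$ sets and (2) for $\Sigma^1_3$ statements each say that every set has a sharp. Zoble \cite{Zo} studied the consistency strength of fragments of (1) for $\Sigma^1_2$ sets. This paper concerns the same question for the whole hierarchy. How strong is (1)? An upper bound is known, and for (2) it is known to be exact (see \cite{Ha}, \cite{FS} and \cite{Wi}).

\begin{thm}\label{known}
(Woodin) If $\lambda$ is the supremum of an increasing $\omega$-sequence of strong cardinals, then (1) and (2) hold after forcing with $Col(\omega,\lambda)$. (Hauser) If (2) is consistent, then so is the existence of infinitely many strong cardinals.
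\end{thm}

\noindent Hauser's theorem does not apply to (1), because the trees representing a projective set have no evident reason to follow its definition into a generic extension. In \cite{FMW} this is overcome by $\Pi^1_1$-Uniformization. Sharps give a projective uniformization of $\Pi^1_2$ relations, which carries that argument one level higher, and there it stops. The other lower bounds of this size, those of Hauser and Schindler \cite{HS} and Schindler \cite{Sc}, take projective uniformization as a hypothesis. We show that no such hypothesis is needed.

\begin{thm}\label{main}
If every projective set is Universally Baire, then there is an inner model with infinitely many strong cardinals.
\end{thm}

\begin{cor}
The following are equiconsistent.
\begin{enumerate}
\item[(a)] Every projective set is Universally Baire.
\item[(b)] Two-step projective generic absoluteness holds.
\item[(c)] There are infinitely many strong cardinals.
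\end{enumerate}
\end{cor}

\noindent The proof of Theorem 2.2 of \cite{Zo} shows that, when $\Sigma^1_2$ sets are captured, countable elementary submodels collapse cardinals of $L$ to cardinals of $L$. We prove the corresponding statement for the core model $K$ and show that it contradicts weak covering. The difficulty is that a countable mouse may fail to be an initial segment of $K$ for a reason that only a larger mouse can see, and we must find such a mouse in a generic extension of the collapsed submodel. Lemma \ref{select} selects one projectively. This is the only new instance of uniformization that we need, and it can be proved outright.

For $L(\R)$ the selection can be made inside $HOD$, and the Universal Baire property then yields determinacy beyond what sharps provide. This is done in the last section.

\begin{thm}\label{LR}
If every set of reals in $L(\R)$ is Universally Baire, then every real belongs to an inner model with a Woodin cardinal, and $\Pi^1_2$ sets are determined.
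\end{thm}

\noindent We do not decide whether (1) implies (2) outright, or whether the hypothesis of Theorem \ref{LR} implies $AD^{L(\R)}$. We work in ZFC, and the pointclasses in the statements above are boldface. We assume familiarity with comparison, copying and the Dodd--Jensen Lemma, as in \cite{Sc} and \cite{Ze}.

\section{Preliminaries}

\noindent A set $A$ is Universally Baire if for every $\eta$ there are trees $T,U$ with $p[T]=A$ which project to complements after any forcing of size at most $\eta$. We use the property through the following form of capturing (compare Section 2 of \cite{Zo}).

\begin{lem}\label{capture}
Let $\theta$ be much larger than $\eta$, let $X\prec H(\theta)$ be countable with $\eta\in X$, and let $H$ and $\bar\eta$ be the collapses of $X$ and $\eta$. Let $g*h$ be $H$-generic for a poset of size at most $\bar\eta$ in $H$.
\begin{enumerate}
\item If $F\in X$ is a partial function on the reals and each of the sets $\{x \mid F(x)(n)=m\}$ is Universally Baire, then $H[g]$ is closed under $F$.
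\item If $A\in X$ is Universally Baire, $x\in H[g]$, and $(x,z)\in A$ for some $z\in H[g][h]$, then $(x,z)\in A$ for some $z\in H[g]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T,U\in X$ be trees for a set $A$ at $\eta$, with collapses $\bar T,\bar U$. Then $p[\bar T]\subseteq A$ and $p[\bar U]\cap A=\emptyset$. Every real of $H[g][h]$ is in one of these projections, so it is in $A$ just in case it is in $p[\bar T]$. Now (2) is the absoluteness of well-foundedness for $\bar T_x$. For (1), take in $X$ a sequence of trees for the given sets. From its collapse $H[g]$ computes $F(x)$.
\end{proof}

\noindent Until Section 5, premice are those of \cite{Sc}. They have Jensen indexing and are below zero hand-grenade, the sharp for a proper class of strong cardinals. Normal trees on them have unique cofinal branches. So iterability is $\Pi^1_2$ for countable premice, and a failure of iterability reflects to countable hulls. We write $o(N)$ for the height of $N$ and $N|\alpha$ for its passive initial segment of height $\alpha$. If $\alpha$ is the largest cardinal of $N$ we read $\alpha^{+N}$ as $o(N)$. For an extender $E$, $\lambda(E)$ is the image of $\crit(E)$. It is the largest cardinal of the level at which $E$ is indexed.

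In this paper a \emph{mouse} is an iterable passive set premouse which satisfies $ZFC^-$. An \emph{iteration map} is the embedding given by a finite stack of normal trees with no drops on their main branches, and its target is an \emph{iterate}. Iteration maps of mice are fully elementary.

Suppose $N|\gamma$ has no largest cardinal. Let $S^N(\gamma)$, or just $S(\gamma)$, be the set of $\delta<\gamma$ such that the indices of extenders of $N|\gamma$ with critical point $\delta$ are unbounded in $\gamma$. We call its size the \emph{depth} of $\gamma$. For the rest of this section and in the next we assume the following.
\begin{enumerate}
\item[$(*)$] Zero hand-grenade does not exist, and the critical point of any extender on an iterable premouse has finite depth.
\end{enumerate}
This holds if there is no inner model with infinitely many strong cardinals, since iterating a counterexample out of the universe would leave such a model behind.

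We need three standard facts about premice.
\begin{enumerate}
\item[(M1)] If $N$ is iterable with top extender $E$, and $\gamma$ is a limit cardinal of $N$ with $\crit(E)<\gamma\le\rho_1(N)$, then $\crit(E)\in S^N(\gamma)$. This is Corollary 1.3 of \cite{Sc}.
\item[(M2)] Say that an embedding $j$ with critical point $\delta$ \emph{begins with} an extender $E$ from the sequence of some premouse if $E$ is the map $X\mapsto j(X)\cap\lambda(E)$ on the subsets of $\delta$ in the domain of $j$. By the initial segment condition below superstrongs (Section 1 of \cite{Sc}), $j$ begins with at most one extender. A nontrivial branch embedding begins with the first extender applied on the branch. An extender determines its index, so no extender is used on both sides of a coiteration.
\item[(M3)] (Dodd--Jensen) There is at most one iteration map between two mice. The mouse order is a prewellorder, and the simultaneous coiteration of countably many equivalent mice ends in a common iterate. The countable iterates of a countable mouse $P$ have a well-founded direct limit, which depends only on the equivalence class of $P$. We write $\pi_P$ for the direct limit map.
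\end{enumerate}
If $\delta\in S(\gamma)$ then $S(\delta)=S(\gamma)\cap\delta$. One inclusion is (M1). The other follows by applying the extenders with critical point $\delta$ and using coherence.

Let $K$ be the core model of \cite{Sc}. We use the following facts about it (see Section 8 of \cite{Sc}, and \cite{St} for the method of thick classes).
\begin{enumerate}
\item[(K1)] $K$ is an iterable weasel, it is unchanged by set forcing, and $\lambda^{+K}=\lambda^+$ for every singular cardinal $\lambda$.
\item[(K2)] The coiteration of a mouse $P$ with $K$ has set length. It gives an iteration map of $P$ into a proper initial segment of the last model on the $K$-side.
\item[(K3)] Let $j_0:K\to W_0$ and $j_1:K\to W_1$ each be the identity or the ultrapower map of a set extender, with $W_0,W_1$ iterable. Then the coiteration of $W_0$ with $W_1$ gives maps $k_0,k_1$ into a common weasel, and $k_0\circ j_0=k_1\circ j_1$.
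\end{enumerate}
The last is the usual consequence of the definability property. Both weasels are universal, and the two composite maps fix a thick class pointwise. Since $K$ is rigid and embeds into every universal weasel, it is the hull of any thick class.

\begin{lem}\label{agree}
Let $P$ be a mouse, and let $\alpha$ be a cardinal of both $P$ and $K$ with $P|\alpha=K|\alpha$. Suppose no critical point below $\alpha$ is used on the $P$-side of the coiteration of $P$ with $K$. Then $P|\alpha^{+P}=K|\alpha^{+P}$.
\end{lem}

\begin{proof}
The last model $Q$ on the $P$-side agrees with $P$ below $\alpha^{+P}=\alpha^{+Q}$. The first index $\nu$ used on the $K$-side, if there is one, exceeds $\alpha$. The last model on that side has $\nu$ as a cardinal and agrees with $K$ below $\nu$. By (K2), $\alpha^{+Q}\le\nu$ and the result follows.
\end{proof}

\noindent We shall have to predict which small critical points can appear in the continuation of a tree. Let $\mathcal U$ be a normal tree on a mouse or iterable weasel, with last model $P^*$. Let $\gamma\le o(P^*)$ lie above all indices used in $\mathcal U$. Suppose that $P^*|\gamma$ has no largest cardinal and that $\gamma$ has finite depth. Let $N$ be the shortest initial segment of $P^*$ with $\rho_\omega(N)<\gamma\le o(N)$, or $P^*$ if there is none. For $\delta$ inaccessible in $P^*|\gamma$, consider an extender with domain $\pow(\delta)\cap P^*|\gamma$ in a normal continuation of $\mathcal U$ with new indices above $\gamma$. The premouse to which it must be applied depends only on $\mathcal U$, $\gamma$ and $\delta$. Call it $N_\delta$. Let $D(\mathcal U,\gamma)$ be the least set $D$ such that
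\begin{enumerate}
\item $D$ includes $S(\gamma)$, and contains the critical point of the top extender of $N$ if this exists and is below $\gamma$;
\item for each $\delta\in D$, $D$ includes $S(\delta)$, and contains the critical point of the top extender of $N_\delta$ if this exists and is below $\delta$.
\end{enumerate}
Each member of $D$ is inaccessible in $P^*|\gamma$ and has finite depth by $(*)$. So $D$ is finite by K\"onig's Lemma.

\begin{lem}\label{exits}
In a normal continuation of $\mathcal U$ whose first new index lies in $(\gamma,o(N)]$, every new critical point below $\gamma$ belongs to $D(\mathcal U,\gamma)$. In particular, if $\gamma$ is a limit cardinal of finite depth in a mouse or iterable weasel, then in a normal tree on it with indices above $\gamma$, every critical point below $\gamma$ belongs to $S(\gamma)$.
\end{lem}

\begin{proof}
We start with an observation. Let $\beta$ be a limit cardinal of an iterable premouse $R$. In a normal tree on $R$ with indices above $\beta$, let $E$ be the first extender with critical point below $\beta$. Then $\crit(E)$ is in $S^R(\beta)$ or is the critical point of the top extender of $R$. Indeed, if $E$ is not the top extender of its model, or if the branch to that model drops to a proper initial segment, then the level at which $E$ is indexed has $\rho_1\ge\beta$ and (M1) applies. Otherwise $E$ is the image of the top extender of $R$ under a map which is the identity on $\beta$.

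Until a critical point below $\gamma$ is used, the continuation is a tree on $N$, in which $\gamma$ is a cardinal. So the first such critical point is in $D$. Suppose a new extender $E$ has critical point $\delta\in D$. The next model is $R=\Ult(N_\delta,E)$, and $S^R(\lambda(E))=S(\delta)$ because $S(\delta)$ is finite. If the top extender of $R$ has critical point below $\lambda(E)$, then that ordinal is below $\delta$ and is the critical point of the top extender of $N_\delta$. By the observation, the next critical point used below $\lambda(E)$ is in $D\cap\delta$. The first assertion follows by induction. For the second take $\mathcal U$ trivial. Then $N$ and all $N_\delta$ are passive, so $D=S(\gamma)$.
\end{proof}

\section{Selecting good mice}

\noindent A \emph{mark} of a mouse or weasel $M$ is an inaccessible cardinal $\mu$ of $M$ of finite depth with $\mu^{+M}\in M$. The \emph{base} of $M$ at $\mu$ is $M|\mu^{+M}$. A set $S$ is \emph{closed} if it is empty or equals $S(\kappa)\cup\{\kappa\}$ for a mark $\kappa$. The base at $S$ is then the base at $\kappa$, or is empty if $S$ is. If $\gamma$ is a limit cardinal of finite depth then $S(\gamma)$ is closed. When $S$ is empty we agree that no ordinal is $\le\max S$.

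If $e$ is an iteration map of $M$ with critical point $\mu$, and $T$ has the same base at $\mu$ as $M$, then $\Ult(T,e)$ denotes the ultrapower of $T$ by the $(\mu,e(\mu))$-extender derived from $e$.

\begin{defn}
By recursion on the depth of a mark $\mu$, a countable mouse $M$ is \emph{good at} $\mu$ if $\Ult(T,e)$ is iterable whenever
\begin{enumerate}
\item $T$ is a countable mouse which has the same base at $\mu$ as $M$ and is good at every element of $S(\mu)$, and
\item $e$ is an iteration map of $M$, given by countable trees, with critical point $\mu$.
\end{enumerate}
$M$ is \emph{good on} $S$ if it is good at every element of $S$.
\end{defn}

\noindent For closed sets of a fixed size this is a projective condition. It is a variant of the $\alpha$-strong mice of Section 6 of \cite{St}. That the number of overlapping strong cardinals controls the complexity of such conditions is an idea of \cite{HS}.

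\begin{lem}\label{preserve}
Let $M$ be good at $\mu$. Then so is any countable iterate of $M$ by a map which is the identity on $\mu+1$. So is any $P$ with an elementary $\tau:P\to M$ which is the identity on $\mu^{+M}+1$.
\end{lem}

\begin{proof}
The first assertion holds because iteration maps compose. For the second, copy an iteration map $e$ of $P$ with critical point $\mu$ to an iteration map $e^*$ of $M$, so that $\tau'\circ e=e^*\circ\tau$ for the last copy map $\tau'$. Then $\crit(e^*)=\mu$, and $[a,f]\mapsto[\tau'(a),f]$ embeds $\Ult(T,e)$ elementarily into $\Ult(T,e^*)$.
\end{proof}

\begin{lem}\label{good}
Let $P$ be a countable mouse and let $S$ be a closed set at which $P$ and $K$ have the same base.
\begin{enumerate}
\item[(a)] Suppose $\theta$ is regular in $K$ and there is an elementary $\tau:P\to K|\theta$ which is the identity on the base. Then $P$ is good on $S$.
\item[(b)] If $P$ is good on $S$ and $e$ is any iteration map of $P$ with critical point in $S$, then $\Ult(K,e)$ is iterable.
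\item[(c)] If $P$ is good on $S$, then no critical point $\le\max S$ is used on the $P$-side of the coiteration of $P$ with $K$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove the three parts together by induction on $|S|$. There is nothing to prove if $S$ is empty. Note that $|S(\mu)|<|S|$ for $\mu\in S$.

(a) Let $\mu\in S$, and let $T$ and $e$ be as in the definition of goodness. Copy $e$ by $\tau$ to an iteration map $e^*:K\to K'$. As in Lemma \ref{preserve} it suffices to show that $\Ult(T,e^*)$ is iterable. Coiterate $T$ with $K$, obtaining $i:T\to Q$ where $Q$ is a proper initial segment of the last model $K^*$ on the $K$-side. All indices exceed $\mu^{+K}$. By Lemma \ref{exits} and (c) for $S(\mu)$, $i$ is the identity on $\mu$. Copy the tree on $K$ by $e^*$ to a tree on $K'$, and let $\pi$ be the copy map defined on $K^*$. Then $\pi$ agrees with $e^*$ on $\pow(\mu)\cap K$. Hence
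$$[a,f]\mapsto\pi\bigl(i(f)\upharpoonright[\mu]^{|a|}\bigr)(a)$$
embeds $\Ult(T,e^*)$ elementarily into $\pi(Q)$, which is iterable.

(b) Let $\mu=\crit(e)$ and suppose the conclusion fails. Then $\Ult(K|\theta,e)$ is not iterable for some regular $\theta$. Collapse a countable elementary submodel which contains a witness to this, the trees giving $e$, and all elements of $P$. We obtain a countable hull $T$ of $K|\theta$ and an iteration map $\bar e$ of $P$, given by countable trees, such that $\Ult(T,\bar e)$ is not iterable. Now $T$ has the same base at $\mu$ as $P$, and is good on $S(\mu)$ by (a). So $P$ is not good at $\mu$, a contradiction.

(c) Suppose $F$ is the first extender on the $P$-side with critical point $\mu\le\max S$, and let $\nu$ be its index. By Lemma \ref{exits}, $\mu\in S$. All indices are above the base, so $F$ is applied to $P$ with no drop and gives an iteration map of $P$. By (b), $W=\Ult(K,F)$ is iterable. Let $j:K\to W$ be the ultrapower map.

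Now coiterate $K$ with $W$, obtaining maps $k$ on $K$ and $l$ on $W$. By (K3), $k=l\circ j$. The weasel $W$ agrees below $\nu$ with the model from which $F$ was taken, and $\nu$ is a cardinal of $W$. Therefore the $K$-side of the new coiteration uses the same extenders of index $\le\nu$ as the old one did, and the indices on the $W$-side exceed $\nu$. In particular $F$ is not used on the $K$-side.

If $l$ is the identity on $\lambda(F)$, then $k=l\circ j$ begins with $F$, contrary to (M2). Otherwise Lemma \ref{exits} gives $\crit(l)\in S^W(\lambda(F))=S(\mu)$. Then $\crit(l)<\mu$, so $k$ and $l$ begin with the same extender. This is again contrary to (M2).
\end{proof}

\noindent The next lemma says that finitely many ordinals decide whether good mice can be compared without moving their base.

\begin{lem}\label{rigid}
Let $P_n$, for $n<\omega$, be countable mice which are good on a closed set $S$ and have the same base at $S$ as $K$. Suppose their simultaneous coiteration gives iteration maps $i_n:P_n\to Q$ which all agree on $S$. Then each $i_n$ is the identity on the base.
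\end{lem}

\begin{proof}
Suppose not, and let $\mu$ be the least ordinal moved by some $i_n$. Then $\mu\le\max S$, so $\mu\in S$ by Lemma \ref{exits}. Thus every $i_n$ has critical point $\mu$ and sends it to the same ordinal $\lambda$. Let $j_n:K\to W_n=\Ult(K,i_n)$. By Lemma \ref{good}(b), $W_n$ is iterable. We have $W_n|\lambda=Q|\lambda$ and $S^{W_n}(\lambda)=S(\mu)$.

Fix $n$ and coiterate $W_0$ with $W_n$, obtaining $k,k'$ with $k\circ j_0=k'\circ j_n$. This equation shows that $k$ and $k'$ agree on $K|\mu$. If they moved an ordinal below $\mu$ they would begin with the same extender, so they do not. By Lemma \ref{exits} they are then the identity on $\lambda$. For $X\in\pow(\mu)\cap K$ we get
$$i_0(X)=k(j_0(X))\cap\lambda=k'(j_n(X))\cap\lambda=i_n(X).$$
By (M2), all the $i_n$ begin with the same extender. It is used in all the trees at the same stage, so there was no disagreement at that stage. This is a contradiction.
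\end{proof}

\noindent We can now make the selection. The proof takes a leftmost branch, using the familiar norms given by direct limits of mice. The point is that Lemma \ref{rigid} keeps the limit good. Reals code countable structures by relations on $\omega$.

\begin{lem}\label{select}
Let $k<\omega$ and let $A\subseteq\R^3$ be $\Pi^1_1$. There is a partial function $F$ with projective graph which has the following property. Suppose $x$ codes, perhaps among other things, a mouse $M$ and a closed set $S$ of size $k$ at which $M$ and $K$ have the same base. Let $B_x$ be the set of $(y,z)$ such that $(x,y,z)\in A$ and $y$ codes a mouse which has that base at $S$ and is good on $S$. If $B_x\neq\emptyset$ then $F(x)\in B_x$.
\end{lem}

\begin{proof}
By adding components to $z$, we may assume $(x,y,z)\in A$ implies that $y$ codes a well-founded structure, and that $z$ codes its satisfaction relation and an isomorphism of the base coded in $x$ with the base coded in $y$. Let $\langle\psi_m\mid m<\omega\rangle$ be a $\Pi^1_1$ scale on $A$. For $(y,z)\in B_x$, let $P$ be the mouse coded by $y$ and let $y_m$ be the element of $P$ numbered $m$. Assign to $(y,z)$ the following sequence of ordinals. First comes the rank of $P$ in the mouse order. Next come the $k$ ordinals $\pi_P(\mu)$ for $\mu\in S$. Then, for each $m$ in turn, come
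$$y(m),\quad z(m),\quad \psi_m(x,y,z),\quad |\pi_P(y_m)|,$$
where the last is the position of $\pi_P(y_m)$ in the order of construction of the direct limit.

Let $B^n_x$ consist of the members of $B_x$ whose first $k+1+n$ ordinals are lexicographically least. Any sequence of points $(y^n,z^n)\in B^n_x$ converges, and the limit $(y,z)$ is independent of the sequence. Put $F(x)=(y,z)$. A countable coiteration decides how two countable mice compare in the mouse order and, if they are equivalent, how the direct limit images of their elements compare. So $F$ has a projective graph.

It remains to see that $(y,z)\in B_x$. By the scale property $(x,y,z)\in A$. Let $P$ and $P_n$ be the structures coded by $y$ and $y^n$. The $P_n$ are equivalent, so their simultaneous coiteration gives maps $i_n:P_n\to Q$ with $Q$ countable and $\pi_Q\circ i_n=\pi_{P_n}$. Hence the $i_n$ agree on $S$. By Lemma \ref{rigid} they are the identity on the base, and by Lemma \ref{preserve} $Q$ is good on $S$. For each $m$ the sequence $i_n(y^n_m)$ is eventually constant. Let $\tau(y_m)$ be its eventual value. Since the satisfaction relations converge to that of $P$, the map $\tau:P\to Q$ is elementary. Since the isomorphisms converge, $\tau$ is the identity on the base. So $P$ is a mouse, and it is good on $S$ by Lemma \ref{preserve}.
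\end{proof}

\noindent Finally we need a projective certificate that a mouse $M$ has missed a subset of a cardinal $\alpha$. There may be infinitely many cardinals strong up to $\alpha$, and we cannot ask for goodness at all of them. Lemma \ref{exits} tells us which finitely many matter.

\begin{defn}\label{rival}
Let $M$ be a countable mouse whose largest cardinal $\lambda$ is a limit cardinal of finite depth. Let $\alpha\le\lambda$ be an infinite cardinal of $M$ and let $S\subseteq\alpha$ be closed. A countable mouse $P$ is an \emph{$(\alpha,S)$-rival} of $M$ if the following hold.
\begin{enumerate}
\item $P|\alpha=M|\alpha$, $\alpha$ is a cardinal of $P$, and $\pow(\alpha)\cap P\not\subseteq M$.
\item $P$ is good on $S$.
\item At some stage $\zeta$ of the coiteration of $P$ with $M$, the branch on the $M$-side has not dropped and sends $\lambda$ to an ordinal $\gamma$ above all earlier indices, and the two models agree below $\gamma$.
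\item If $\mathcal U$ is the tree on $P$ up to this stage, then every element of $D(\mathcal U,\gamma)\cap\alpha$ is $\le\max S$. So is the first critical point below $\alpha$ used in $\mathcal U$, if there is one.
\end{enumerate}
\end{defn}

\begin{lem}\label{norival}
Let $\lambda$ be a limit cardinal of $K$ of finite depth such that $M=K|\lambda^{+K}$ is countable. Then $M$ has no rivals.
\end{lem}

\begin{proof}
Suppose $P$ is an $(\alpha,S)$-rival, and coiterate $P$ with $K$. Up to stage $\zeta$ this uses the same extenders as the coiteration with $M$, and later indices exceed $\gamma$. At stage $\zeta$ the model on the $K$-side is a weasel $K'$ in which $\gamma$ is a cardinal. So every bounded subset of $\gamma$ in this or a later model on that side is in $K'|\gamma$.

Let $P^*$ and $N$ be as in the definition of $D(\mathcal U,\gamma)$. The first new index on the $P$-side, if there is one, is at most $o(N)$. Otherwise $N\ne P^*$, so $N$ projects below $\gamma$, and $N$ would be a proper initial segment of one of the models on the $K$-side just mentioned. Thus Lemma \ref{exits} applies. By (4), if a critical point below $\alpha$ is ever used on the $P$-side, then the first one is $\le\max S$. Lemma \ref{good}(c) rules this out. By Lemma \ref{agree}, $\pow(\alpha)\cap P\subseteq K|\alpha^{+K}\subseteq M$, contradicting (1).
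\end{proof}

\section{The equiconsistency}

\noindent We now prove Theorem \ref{main}, from which the corollary follows by Theorem \ref{known}. Assume that every projective set is Universally Baire and that there is no inner model with infinitely many strong cardinals. Then $(*)$ holds. Its negation is $\Sigma^1_3$, so by Theorem 3.4 of \cite{FMW} it holds in every set generic extension as well.

As $K$ has finitely many strong cardinals, a club class of cardinals have finite depth in $K$. Fix a singular cardinal $\lambda$ among them, so that $\lambda^{+K}=\lambda^+$. Let $X$ and $H$ be as in Lemma \ref{capture}, with $\eta=\lambda^+$ and $K|\lambda^+\in X$. Let $M$ and $\bar\lambda$ be the collapses of $K|\lambda^+$ and $\lambda$, and let $g\subset Col(\omega,o(M))$ be $H$-generic.

By Lemma \ref{capture}(1), $H[g]$ is closed under all partial functions with lightface projective graph. In particular it is $\Sigma^1_2$ correct, by $\Pi^1_1$-Uniformization, and so it is correct about which of its countable premice are mice. Lemmas \ref{good}(a) and \ref{norival}, applied in $V^{Col(\omega,\lambda^+)}$, give statements about $K|\lambda^+$ whose quantifiers range over countable objects. By elementarity,
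\begin{equation}\label{inside}
H[g]\models\text{$M$ is good at each of its marks and has no rivals.}
\end{equation}
Below, $K$ always means the core model of $V$.

\begin{lem}\label{absolute}
Let $P$ be a mouse which is countable in $H[g]$, and let $\mu$ be a mark at which $P$ and $K$ have the same base. Then $P$ is good at $\mu$ if and only if $H[g]$ thinks so.
\end{lem}

\begin{proof}
We use induction on the depth of $\mu$. A counterexample $T,e$ in the sense of $H[g]$ is a counterexample in $V$, by the induction hypothesis and $\Sigma^1_2$ correctness. Conversely, suppose $T,e$ is a counterexample in $V$. The assertion that $T$ has the right base at $\mu$, and that $\Ult(T,e)$ is not iterable for some $e$ as in the definition, is $\Sigma^1_2$ in codes $x$ for $(P,\mu,S(\mu))$ and $y$ for $T$. Write it as $\exists z\,(x,y,z)\in A$ with $A$ lightface $\Pi^1_1$. Take $x\in H[g]$, and let $F$ be given by Lemma \ref{select} for $A$ and $k=|S(\mu)|$. Then $F(x)\in H[g]$ codes a counterexample, and by the induction hypothesis $H[g]$ recognizes it as one.
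\end{proof}

\begin{lem}\label{condense}
$\bar\lambda$ is a cardinal of $K$ and $M=K|\bar\lambda^{+K}$.
\end{lem}

\begin{proof}
Let $\alpha\le\bar\lambda$ be an infinite cardinal of both $M$ and $K$ with $M|\alpha=K|\alpha$. We show that $M|\alpha^{+M}=K|\alpha^{+K}$. The lemma then follows by induction, as the initial and limit steps are trivial. Note that $M$ and $K$ have the same base at every mark below $\alpha$.

Coiterate $M$ with $K$. Suppose a critical point below $\alpha$ is used on the $M$-side, and let $\kappa$ be the first. It is a mark of $M$ by $(*)$. By (\ref{inside}) and Lemma \ref{absolute}, $M$ is good on $S(\kappa)\cup\{\kappa\}$. This contradicts Lemma \ref{good}(c). So by Lemma \ref{agree}, $M|\alpha^{+M}=K|\alpha^{+M}$.

Suppose now that $K$ has a subset of $\alpha$ which is not in $M$. We produce a rival of $M$. By (K2) the main branch on the $M$-side does not drop. Let $\gamma$ be the final image of $\bar\lambda$. Each extender on this branch has critical point below the current image of $\bar\lambda$, which is the largest cardinal. So its index is below the next image of $\bar\lambda$. It follows that all indices on the $M$-side are below $\gamma$. Let $\zeta$ be the first stage whose index exceeds $\gamma$, or the last stage if there is none, and let $\mathcal U$ be the tree on $K$ up to $\zeta$. Then clause (3) of Definition \ref{rival} holds with $K$ in place of $P$.

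Consider the elements of $D(\mathcal U,\gamma)\cap\alpha$ together with the first critical point below $\alpha$ used in $\mathcal U$. These are finitely many marks of $M$. If $\kappa$ is the largest let $S=S(\kappa)\cup\{\kappa\}$, and if there are none let $S=\emptyset$. Take a regular $\chi$ so large that $\mathcal U$ can be regarded as a tree on $K|\chi$. Collapse a countable elementary submodel containing these objects and all elements of $M$, and let $P$ be the image of $K|\chi$. By elementarity $P$ satisfies (1), (3) and (4), and by Lemma \ref{good}(a) it satisfies (2). So $P$ is an $(\alpha,S)$-rival of $M$.

For a mouse $P$, the conjunction of (1), (3) and (4) is $\Sigma^1_2$ in codes for $P$ and $(M,\alpha,S)$. By Lemma \ref{select} and the closure of $H[g]$, some $(\alpha,S)$-rival of $M$ is coded in $H[g]$. By Lemma \ref{absolute}, $H[g]$ thinks it is a rival. This contradicts (\ref{inside}).
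\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k$ be the depth of $\lambda$. Let $A$ be the set of pairs $(x,z)$ such that
\begin{enumerate}
\item $x$ codes a passive premouse $B$ with no largest cardinal whose height $\beta$ has depth $k$, and
\item $z$ codes, relative to $x$, a countable list which includes $\pow(\beta)\cap N$ for every countable mouse $N$ such that $N|\beta=B$, $\beta$ is a cardinal of $N$, and $N$ is good on $S(\beta)$.
\end{enumerate}
This set is lightface projective, so it is Universally Baire and belongs to $X$.

Let $g_0\subset Col(\omega,\bar\lambda)$ be $H$-generic and let $x\in H[g_0]$ code $B=M|\bar\lambda=K|\bar\lambda$. If $N$ is as in (2), then by Lemmas \ref{exits} and \ref{good}(c) no critical point below $\bar\lambda$ is used on the $N$-side of its coiteration with $K$. So $\pow(\bar\lambda)\cap N\subseteq M$ by Lemmas \ref{agree} and \ref{condense}. Also $M$ itself is as in (2), by Lemmas \ref{condense} and \ref{good}(a). Thus $(x,z)\in A$ exactly when the list coded by $z$ includes $\pow(\bar\lambda)\cap M$.

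There is such a $z$ in any extension of $H[g_0]$ by $Col(\omega,o(M))$. By Lemma \ref{capture}(2) there is one in $H[g_0]$. Hence $o(M)$ is countable in $H[g_0]$. But $o(M)=\bar\lambda^{+H}$ is the $\omega_1$ of $H[g_0]$, a contradiction.
\end{proof}

\section{Capturing $L(\R)$ implies $\Pi^1_2$ determinacy}

\noindent This section is independent of the last two. Fix a real $r$, and call a model of ZFC containing $r$ \emph{small} if it has no inner model which contains $r$ and has a Woodin cardinal. We use the main theorem of Jensen and Steel \cite{JS}, relativized to $r$. It gives in each small model a definable core model, now denoted $K$, with the following properties.
\begin{enumerate}
\item[(J1)] $K$ is unchanged by set forcing.
\item[(J2)] $K|\omega_1$ is defined over $J_{\omega_1}(\R)$ from $r$ by a fixed formula.
\item[(J3)] $\lambda^{+K}=\lambda^+$ for every singular cardinal $\lambda$.
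\end{enumerate}
The device of combining (J1) with Vop\v{e}nka's theorem comes from core model arguments in models without choice, as in \cite{Sc2}.

\begin{proof}[Proof of Theorem \ref{LR}]
By Theorem 3.4 of \cite{FMW} every set has a sharp, and this persists to set generic extensions. Suppose an inner model containing $r$ has a Woodin cardinal $\delta$, and let $b$ be a set of ordinals in it which codes its $V_\delta$. Then $\delta$ is Woodin in $L[b]$. A countable hull of $b^\#$ gives a bounded subset $\bar b$ of $\omega_1$ such that $L[\bar b]$ contains $r$ and has a Woodin cardinal below $\omega_1^V$. In particular, forcing over $V$ without adding reals preserves smallness.

Assume toward a contradiction that $V$ is small. Let $G\subset Col(\omega_1,\R)$ be $V$-generic and put $V'=L(\R)[G]$. This is a small model of ZFC which is constructible from a set of ordinals. For a bounded $a\subset\omega_1$ let
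$$N_a=HOD^{L(\R)}_{r,a}.$$
By homogeneity $N_a=HOD^{V'}_{r,a}$, so $V'$ is a set generic extension of $N_a$ by Vop\v{e}nka's theorem. By (J1) all the $N_a$ have the same core model $K'$, and $K'$ is definable in $L(\R)$ from $r$.

We use the following two objects of $L(\R)$. Suppose $x$ codes a countable ordinal $\beta$ and a bounded $a\subset\omega_1$, where $a$ in turn codes a sequence of subsets of $\beta$. Let $F(x)$ code, relative to $x$, the least subset of $\beta$ in the canonical well-order of $N_a$ which is not on that sequence, if there is one. Let $A$ be the set of $(x,z)$ such that $x$ codes an ordinal $\beta$ and $z$ codes, relative to $x$, a countable list which includes $\pow(\beta)\cap K'$.

Let $\lambda$ be singular and put $\eta=2^\lambda$. Take $X$ and $H$ as in Lemma \ref{capture}, where $X$ contains $r$, $F$, $A$, $K|\lambda^+$ and a subset of $\eta$ coding an enumeration of $\pow(\lambda)$. Let $a$, $\bar\lambda$ and $M$ be the collapses of this subset, of $\lambda$ and of $K|\lambda^+$. We claim that
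$$\pow(\bar\lambda)\cap N_a=\pow(\bar\lambda)\cap H.$$
The right side is enumerated by $a$, so it is included in the left. Suppose $Y$ is the least member of the left side which is not in $H$. By Lemma \ref{capture}(1) for $F$, we have $Y\in H[g]$ for every $H$-generic $g\subset Col(\omega,\bar\eta)$. Taking two mutually generic filters gives $Y\in H$. This proves the claim.

Let $g_0\subset Col(\omega,\bar\lambda)$ be $H$-generic. By the claim it is $N_a$-generic, and $H[g_0]$ and $N_a[g_0]$ have the same reals and the same $\omega_1$, namely $o(M)$. By (J1), (J2) and the elementarity of $X$, we get $M=K'|o(M)$. As $o(M)$ is a cardinal of $K'$,
$$\pow(\bar\lambda)\cap K'=\pow(\bar\lambda)\cap M.$$
Let $x\in H[g_0]$ code $\bar\lambda$. After collapsing $o(M)$ over $H[g_0]$ there is a $z$ with $(x,z)\in A$, so by Lemma \ref{capture}(2) there is one in $H[g_0]$. Thus $\pow(\bar\lambda)\cap M$ is countable in $H[g_0]$. By (J3) every ordinal below $o(M)$ is coded by a member of this set. So $o(M)$ is countable in $H[g_0]$, a contradiction.

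As $r$ was arbitrary, every real $r$ belongs to a model $L[\bar b]$ as in the first paragraph, with a countable Woodin cardinal $\delta$. Since $\bar b^\#$ exists there is in $V$ an $L[\bar b]$-generic $h\subset Col(\omega,\delta)$. By a theorem of Woodin (see \cite{Ne}), collapsing a Woodin cardinal to $\omega$ gives determinacy for all games which are $\Delta^1_2$ in a real of the ground model. A game which is $\Delta^1_2(r)$ in $V$ is still $\Delta^1_2(r)$ in $L[\bar b][h]$, and a winning strategy for it there is winning in $V$, both by Shoenfield absoluteness. So all $\Delta^1_2$ games are determined. By a theorem of Martin (see \cite{KS}) this implies $\Pi^1_2$ determinacy.
\end{proof}

\end{document}
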